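\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\ra}{\rightarrow}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Exotic $\BR^4$'s admit no circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth manifold which is homeomorphic to $\BR^4$
and admits a nontrivial smooth circle action is diffeomorphic to
$\BR^4$, and deduce that every Riemannian metric on an exotic
$\BR^4$ has a discrete isometry group. More generally, we prove
that a smoothing of a punctured topological 4--manifold which
admits a circle action is standard at each puncture, and we list
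all such smoothings of punctured closed simply connected
4--manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Two questions about open 4--manifolds are settled here. The first
is whether an exotic $\BR^4$, that is, a smooth manifold
homeomorphic but not diffeomorphic to $\BR^4$, can carry a circle
action. For the 4--sphere the answer has long been understood. The
work of R.~Fintushel \cite{fin77}, \cite{fin78} and P.~Pao
\cite{pao} in the 1970's, completed by the proof of the Poincar\'e
conjecture, shows that a homotopy 4--sphere with a circle action is
standard. Their method simplifies a compact orbit space in finitely
many steps. It does not apply directly to an open manifold, whose
orbit space and singular set may be wild at infinity.

The symmetries of exotic $\BR^4$'s were asked about as early as the
1984 Boulder conference on transformation groups (see
\cite{edmonds}). In 1999 L.~Taylor showed that if the circle acts
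effectively on a smoothing of $\BR^4$, then each compact
submanifold embeds smoothly in an integral homology 4--sphere
\cite[Theorem 2.1]{taylor}. He used this to construct exotic
$\BR^4$'s on which every metric has a finite isometry group. His
condition excludes many large exotic $\BR^4$'s, but it is
automatically satisfied by the uncountably many which are open
subsets of the standard $\BR^4$ \cite{df}. In 2018 R.~Gompf
\cite{gompf18} went in the other direction and produced exotic
$\BR^4$'s on which every countable subgroup of $SL(4,\BR)$ acts
effectively. To our knowledge, Taylor's theorem has remained the
strongest restriction on circle actions. We prove:

\begin{theorem}\label{thm:R4}
A smooth manifold which is homeomorphic to $\BR^4$ and admits a
nontrivial smooth circle action is diffeomorphic to $\BR^4$.
\end{theorem}

\medskip

The action itself need not be linear, as one sees by deleting a
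fixed point from one of Pao's nonlinear actions on $S^4$
\cite{pao}. Also, Gompf's examples show that the circle cannot be
replaced by its torsion subgroup.

The idea comes from S.~Baldridge's proof of the Seiberg--Witten
vanishing theorem for circle actions with fixed points
\cite{baldridge}. He used the results of Fintushel and Pao to split
off standard pieces, and he produced smoothly embedded 2--spheres
as preimages of arcs in the orbit space. We use the same two steps
one dimension higher, with the point at infinity as the fixed
point. The preimages of suitable disks and 2--spheres in the orbit
space are smooth invariant 3--spheres which close in on the end,
and the pieces between them are standard by Fintushel and Pao.
Taylor's argument also lifts a surface from the orbit space, but
one of uncontrolled genus. To reach genus zero we use simple
connectivity at infinity. This is familiar when the orbit space is
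a manifold, from the work of C.~H.~Edwards \cite{edwards} and
C.~T.~C.~Wall \cite{wall} on open 3--manifolds. When exceptional
orbits run out to infinity, the orbit space near the end is a bad
orbifold, and the orbifold theorem \cite{blp} supplies the spheres.

D.~McMillan's theorem on contractible 3--manifolds \cite{mcmillan}
implies that $\BR$ cannot act properly on an exotic $\BR^4$
(compare \cite{cn}). Together with Theorem \ref{thm:R4} this gives:

\begin{corollary}\label{cor:isom}
A Lie group which acts smoothly, effectively and properly on an
exotic $\BR^4$ is discrete. In particular, every Riemannian metric
on an exotic $\BR^4$ has a discrete isometry group, and no complete
metric has a nonzero Killing field.
\end{corollary}

Here ``discrete'' cannot be improved to ``finite,'' because some
exotic $\BR^4$'s have complete metrics with infinite isometry group
\cite{gompf18}.

\medskip

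Since $\BR^4$ is $S^4$ with a point removed, Theorem \ref{thm:R4}
leads to the second question: which smoothings of punctured
4--manifolds admit circle actions? There are many candidates.
F.~Quinn showed that every connected topological 4--manifold
becomes smoothable when a point is removed \cite{quinn}, and Gompf
showed that it then has uncountably many smoothings \cite{gompf93}.
A circle action allows the point to be put back.

\begin{theorem}[Filling the punctures]\label{thm:fill}
Let $M$ be a connected topological 4--manifold without boundary,
let $Q\subset M$ be finite, and let $X$ be a smoothing of
$M\setminus Q$ which admits a nontrivial smooth circle action.
\begin{enumerate}
\item Each $q\in Q$ has a compact neighborhood $D$ such that
$D\setminus\{q\}$ is a smooth submanifold of $X$ diffeomorphic to
$S^3\times[0,\infty)$.

\item There is a smooth manifold $M'$ homeomorphic to $M$, a
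nontrivial smooth circle action on $M'$, and a set $Q'$ of $|Q|$
fixed points, such that $X$ is diffeomorphic to $M'\setminus Q'$.
\end{enumerate}
\end{theorem}

The manifold $M$ need not be compact or orientable, so (1) also
applies to an action defined only near the puncture. The
diffeomorphisms are not claimed to be equivariant. An immediate
consequence of (2) is:

\begin{corollary}
If $M$ is not smoothable, then no smoothing of $M\setminus Q$
admits a nontrivial smooth circle action.
\end{corollary}

For closed simply connected $M$ we obtain a complete list.

\begin{theorem}\label{thm:list}
Let $M$ be a closed, simply connected topological 4--manifold, let
$Q\subset M$ be finite and nonempty, and let $X$ be a smoothing of
$M\setminus Q$. The following are equivalent.
\begin{enumerate}
\item Some Riemannian metric on $X$ has a nondiscrete isometry
group.

\item $X$ admits a nontrivial smooth circle action.

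\item $X$ is diffeomorphic to the complement of $|Q|$ points in a
connected sum of copies of $S^4$, $\CP^2$, $\overline{\CP}^2$ and
$S^2\times S^2$.
\end{enumerate}
\end{theorem}

These connected sums are determined up to diffeomorphism by their
intersection forms. So among the uncountably many diffeomorphism
types of smoothings of $M\setminus Q$, at most one has a circle
action. For $S^4$ with two punctures this says that no exotic
$S^3\times\BR$ has one, and it is natural to ask about other
cross--sections.

\begin{question}
For which closed 3--manifolds $N$ is every smoothing of
$N\times\BR$ with a nontrivial smooth circle action diffeomorphic
to the product smoothing?
\end{question}

Our proof for $N=S^3$ caps off the region between two
cross--sections with balls in order to apply Fintushel's theorem.
For any other $N$ which admits a circle action, a different
argument would be needed at that step.

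\section{Proofs}

From now on $M$ is a connected topological 4--manifold without
boundary. Circle actions on smooth manifolds are smooth and
nontrivial, and after dividing by the kernel we take them to be
effective. All of the results above rest on the next theorem.

\begin{theorem}\label{thm:main}
Let $q\in M$ and let $X$ be a smoothing of $M\setminus\{q\}$ with a
circle action. Then every neighborhood of $q$ contains a closed
topological 4--ball $D$, with $q$ in its interior, such that
$D\setminus\{q\}$ is invariant and $\partial D$ is a smoothly
embedded invariant 3--sphere in $X$.
\end{theorem}

To use these spheres we need two classification results. The first
is that every circle action on $S^3$ is smoothly conjugate to a
linear one (see \cite{orlik}). The second was proved in
\cite{fin77}, \cite{fin78}, using Pao's replacement trick
\cite{pao}, under a hypothesis which G.~Perelman's proof of the
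Poincar\'e conjecture \cite{mt} has since removed. See also
\cite{gr} for the smooth statement.

\begin{theorem}[Fintushel, Pao]\label{thm:FP}
A closed, simply connected, smooth 4--manifold with a circle action
is diffeomorphic to a connected sum of copies of $S^4$, $\CP^2$,
$\overline{\CP}^2$ and $S^2\times S^2$. In particular, if it is
homeomorphic to $S^4$ then it is diffeomorphic to $S^4$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:R4} and \ref{thm:fill},
assuming Theorem \ref{thm:main}]
Fix $q\in Q$ and apply Theorem \ref{thm:main} to the manifold
$X\cup\{q\}$. We get balls $D_1,D_2,\ldots$ with
$D_{i+1}\subset\Int D_i$ and $\bigcap D_i=\{q\}$. Each region
\[ C_i=D_i\setminus\Int D_{i+1} \]
is a compact, smooth, invariant submanifold of $X$ bounded by two
3--spheres. The actions on these spheres are linear, so we may use
equivariant collars to attach two 4--balls with linear actions. The
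result is a closed smooth manifold $Z_i$ with a circle action.
Every homeomorphism of $S^3$ extends over the 4--ball, so $Z_i$ is
homeomorphic to the union of $D_i$ and a ball, and hence to $S^4$.
By Theorem \ref{thm:FP} it is diffeomorphic to $S^4$. Thus $C_i$ is
obtained from $S^4$ by deleting the interiors of two disjoint
smoothly embedded balls. The disk theorem \cite{palais} moves these
to round balls, so $C_i$ is diffeomorphic to $S^3\times[i,i+1]$.

Such a diffeomorphism can be prescribed on $\partial D_i$, by
composing it with a map of the form $\varphi\times\mathrm{id}$, and
it can be made compatible with given collars. Choosing the
diffeomorphisms one after another, we obtain a diffeomorphism
\[ D_1\setminus\{q\}=\bigcup_{i\geq1} C_i\;\cong\;
\partial D_1\times[1,\infty) \]
which is the identity on $\partial D_1$. This proves part (1) of
Theorem \ref{thm:fill}.

Take the balls $D_1$ for the different points of $Q$ to be
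disjoint, and form $M'$ by replacing each of them with a linear
4--ball attached equivariantly. Then $M'$ is a smooth manifold with
a circle action and is homeomorphic to $M$. Let $Q'$ be the set of
centers of the new balls. A linear ball minus its center is also a
half--open collar on its boundary, so $X\cong M'\setminus Q'$. This
proves part (2).

If $X$ is homeomorphic to $\BR^4$, take $M$ to be its one--point
compactification. Then $M'$ is diffeomorphic to $S^4$ by Theorem
\ref{thm:FP}, and $X$ is diffeomorphic to
$S^4\setminus\{\mathrm{point}\}=\BR^4$.
\end{proof}

We now describe the action near $q$. By a {\em coordinate ball} we
mean an open round ball centered at $q$ in a fixed topological
chart $\BR^4\subset M$. Let $B$ be one. The union $S^1\cdot\partial
B$ of the orbits which meet $\partial B$ is a compact subset of
$X$. Orbits are connected, so an orbit which meets $B$ and misses
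$\partial B$ lies in $B$. Hence $B\setminus(S^1\cdot\partial B)$ is
an open neighborhood of $q$ made up of $q$ and entire orbits. It
follows that the action extends continuously to $M$ with $q$ fixed,
and that $q$ has arbitrarily small connected, invariant, open
neighborhoods. Let $F\subset M$ be the fixed point set of the
extended action.

Given any coordinate ball $B$, we can therefore choose
neighborhoods
\begin{equation}\label{eq:nest}
q\in U'\subset B'\subset U\subset B,
\end{equation}
where $B'$ is a coordinate ball and $U$, $U'$ are connected,
invariant and open. Put $U^*=U\setminus\{q\}$. Because
$B'\setminus\{q\}$ is simply connected,
\begin{equation}\label{eq:null}
\mbox{every loop in $U'\setminus\{q\}$ is null--homotopic in $U^*$.}
\end{equation}

Let $\pi:U^*\ra Y$ be the projection to the orbit space. The smooth
manifold $U^*$ is orientable, and no nontrivial element of $S^1$
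acts trivially on an open subset of it. By the slice theorem, an
orbit with isotropy group $\BZ_m$ has a neighborhood
$S^1\times_{\BZ_m}\BR^3$, where $\BZ_m$ acts faithfully by
rotations about an axis. So if $U^*$ has no fixed points, then $Y$
is an orientable 3--orbifold whose singular set is a 1--manifold,
weighted by the orders of the isotropy groups. Near a point of a
fixed surface the action is the rotation of the first factor of
$\BC\times\BR^2$, and $\pi(z,w)=(|z|^2,w)$. Fixed surfaces thus
appear as the boundary of $Y$.

We will find surfaces in $Y$ with the following three results. The
first two are Dehn's lemma and the sphere theorem
\cite[Chapter 4]{hempel}. The third is a consequence of the
orbifold theorem, proved by M.~Boileau, B.~Leeb and J.~Porti
\cite[Corollary 1.3]{blp}.

\begin{theorem}\label{thm:3d}
\mbox{}
\begin{enumerate}
\item A two--sided smooth simple closed curve in the boundary of a
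smooth 3--manifold $Y$ which is null--homotopic in $Y$ bounds a
smooth, properly embedded disk.

\item Let $Y$ be a connected, orientable, smooth 3--manifold and
let $H$ be a proper subgroup of $\pi_2(Y)$ invariant under
$\pi_1(Y)$. Then some smoothly embedded 2--sphere represents a
class outside $H$.

\item Let $\mathcal{O}$ be a compact, connected, orientable
3--orbifold, possibly with boundary. Then either $\mathcal{O}$ is
the quotient of a compact 3--manifold by a finite group, or it
contains a bad 2--suborbifold, that is, a 2--sphere with exactly
one cone point or with exactly two cone points of different orders.
\end{enumerate}
\end{theorem}

Finally, suppose that $\Sigma\subset U^*$ is a smoothly embedded
invariant 3--sphere. It is bicollared in $B$, which is homeomorphic
to $\BR^4$, so by M.~Brown's Schoenflies theorem \cite{brown} it
bounds a closed topological ball $D(\Sigma)\subset B$. The interior
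of this ball is a component of $M\setminus\Sigma$, and $S^1$ is
connected, so $D(\Sigma)$ is invariant. To prove Theorem
\ref{thm:main} it is therefore enough to find, for all sufficiently
small $B$, such a sphere with $q\in D(\Sigma)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case where $q$ is not isolated in $F$ is treated in Lemma
\ref{lem:bdry} below. So assume that $B\cap F=\{q\}$. We first show
that $U^*$ contains a smooth invariant lens space $\Sigma$. Here
$S^3$ counts as a lens space, but $S^1\times S^2$ does not.

Suppose the action is free on some punctured neighborhood of $q$.
Take $B$ small enough that it is free on $B\setminus\{q\}$, and
choose neighborhoods as in (\ref{eq:nest}). Then $\pi:U^*\ra Y$ is
a principal circle bundle over an orientable 3--manifold. In the
exact sequence
\[ \pi_2(Y)\stackrel{\partial}{\ra}\pi_1(S^1)\ra\pi_1(U^*) \]
the last map is trivial by (\ref{eq:null}), so $\partial$ is onto.
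Up to sign, $\partial$ is evaluation of the Euler class. It
therefore factors through $H_2(Y;\BZ)$, and its kernel is a proper
subgroup invariant under $\pi_1(Y)$. Theorem \ref{thm:3d}(2) gives
an embedded sphere $S\subset Y$ over which the bundle has nonzero
Euler number. Its preimage $\Sigma=\pi^{-1}(S)$ is a lens space.

Suppose instead that the action is not free on any punctured
neighborhood of $q$, and again choose neighborhoods as in
(\ref{eq:nest}). Some $x\in U'\setminus\{q\}$ has isotropy group
$\BZ_m$ with $m>1$. The loop
\[ \gamma(t)=e^{2\pi i t/m}\cdot x,\qquad 0\leq t\leq 1, \]
is null--homotopic in $U^*$ by (\ref{eq:null}). The null--homotopy
lies in a compact, connected, invariant, smooth submanifold
$K\subset U^*$ of codimension zero; take a component of a large
regular sublevel set of a proper invariant smooth function
$U^*\ra[0,\infty)$. Then $\mathcal{O}=K/S^1$ is a compact,
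connected, orientable 3--orbifold.

We claim that $\mathcal{O}$ is not covered by a manifold. If it
were, pulling back $K\ra\mathcal{O}$ to that manifold would give a
principal circle bundle $\widetilde{K}$ and an equivariant map
$\widetilde{K}\ra K$. This map is locally the quotient map
$S^1\times V\ra S^1\times_{\BZ_k}V$ for a slice $V$, so it is a
covering map. A lift of $\gamma$ has the form $t\mapsto e^{2\pi i
t/m}\cdot\tilde{x}$, and it is not closed because the action on
$\widetilde{K}$ is free. But a null--homotopic loop lifts to a
loop. This proves the claim.

By Theorem \ref{thm:3d}(3), $\mathcal{O}$ contains a bad
2--suborbifold $S$. Regard $S$ as a sphere with two cone points of
orders $a\neq b$, where order $1$ is allowed. Its preimage
$\Sigma=\pi^{-1}(S)$ is a smooth invariant 3--manifold, Seifert
fibered over $S$, and so is a union of two solid tori. If
$(a,\alpha)$ and $(b,\beta)$ are its unnormalized Seifert
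invariants, then
\[ H_1(\Sigma;\BZ)\cong\BZ/(a\beta+b\alpha)\BZ. \]
Since $\gcd(a,\alpha)=\gcd(b,\beta)=1$, the equation
$a\beta+b\alpha=0$ would force $a$ and $b$ to divide each other.
Hence this group is finite, and $\Sigma$ is again a lens space.

Next we show that $\Sigma$ is a 3--sphere, by an argument of
W.~Hantzsche \cite{hantzsche}. The one--point compactification of
$B$ is a topological 4--sphere, which the bicollared submanifold
$\Sigma$ divides into two compact manifolds $A_1$ and $A_2$. The
Mayer--Vietoris sequence gives
\[ H_1(\Sigma;\BZ)\cong H_1(A_1;\BZ)\oplus H_1(A_2;\BZ), \]
so both summands are finite. By Alexander duality
$H_1(A_2;\BZ)\cong H^2(A_1;\BZ)$, and the torsion subgroup of the
latter is isomorphic to $H_1(A_1;\BZ)$. Thus the two summands are
isomorphic. A finite cyclic group of the form $G\oplus G$ is
trivial, so the lens space $\Sigma$ is $S^3$.

It remains to locate $q$. By the Brouwer fixed point theorem, each
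subgroup $\BZ_{2^j}\subset S^1$ has a fixed point in the invariant
ball $D(\Sigma)$. These fixed point sets are compact and nested, so
they have a common point. That point is fixed by a dense subgroup
of $S^1$, and so it lies in $B\cap F=\{q\}$. Hence $q\in
D(\Sigma)$.
\end{proof}

In the remaining case the orbit space has boundary, and we lift a
disk instead of a sphere. The action is only continuous at $q$, so
we need two classical facts about continuous actions on a
topological manifold.

\begin{enumerate}
\item[(a)] (Smith) For a prime $p$, the fixed point set of a
$\BZ_p$--action is locally connected, and each of its components is
a cohomology manifold over $\BZ_p$ \cite[Chapter V]{borel}. A
component of dimension two is a topological surface
\cite[Theorem V.16.32]{bredon}.

\item[(b)] (Floyd) For a circle action, each point has a
neighborhood in which only finitely many isotropy groups occur
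\cite[Chapter VI]{borel}.
\end{enumerate}

\begin{lemma}\label{lem:bdry}
Suppose that $q$ is not isolated in $F$. Then for all sufficiently
small $B$ there is a smoothly embedded invariant 3--sphere
$\Sigma\subset U^*$ with $q\in D(\Sigma)$.
\end{lemma}

\begin{proof}
We work in a connected invariant open neighborhood of $q$ contained
in a coordinate ball. For a prime $p$, let $F_p$ be the fixed point
set of $\BZ_p\subset S^1$ in this neighborhood, and let $P$ be its
component through $q$. By (a), $P$ is open in $F_p$. Since $F$
accumulates at $q$, the set $P$ contains infinitely many points of
$F$. Away from $q$ it is a smooth submanifold, of even codimension
because $\BZ_p$ preserves orientation. Its dimension is not $0$
since it is connected and infinite, and not $4$ since the action is
effective. By (a) again, $P$ is a topological surface.

Now $P\setminus\{q\}$ is a connected, smooth, invariant surface
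containing infinitely many fixed points. A nontrivial circle action
on a connected surface has at most two fixed points, so $P\subset
F$. Thus $F$ is a surface near $q$, and for each prime $p$ the sets
$F_p$ and $F$ agree near $q$. By (b), only finitely many primes
divide the orders of the finite isotropy groups near $q$. It
follows that near $q$ the action is free away from $F$.

Choose an open disk neighborhood $\Delta$ of $q$ in $F$. Take $B$
so small that $B\cap F\subset\Delta$ and all points of $B\setminus
F$ have trivial isotropy, and choose neighborhoods as in
(\ref{eq:nest}). Then $Y$ is a smooth 3--manifold whose boundary is
identified with $F\cap U^*$. Let $c\subset(\Delta\cap
U')\setminus\{q\}$ be a smooth simple closed curve which encloses
$q$ in $\Delta$. It is two--sided in $\partial Y$. By
(\ref{eq:null}) it is null--homotopic in $U^*$, and hence in $Y$.
By Theorem \ref{thm:3d}(1) it bounds a smooth, properly embedded
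disk $S\subset Y$, which we take transverse to $\partial Y$.

The local form $\pi(z,w)=(|z|^2,w)$ shows that $\Sigma=\pi^{-1}(S)$
is a smooth closed submanifold which meets $F$ transversely along
$c$. It is obtained from $S^1\times S$ by collapsing each circle
over $\partial S$ to a point, so it is a 3--sphere.

The set $D(\Sigma)\cap F$ is a compact subset of $\Delta$ whose
frontier in $\Delta$ lies in $c$. By transversality it contains
points off $c$, so it contains an entire component of
$\Delta\setminus c$. The outer component does not lie in any
compact subset of $\Delta$. Therefore $D(\Sigma)$ contains the
inner component, and with it the point $q$.
\end{proof}

One more lemma passes from circle actions to proper actions. It
uses McMillan's theorem \cite{mcmillan} in the following form,
which incorporates the Poincar\'e conjecture: if $W$ is a
contractible open 3--manifold, then $W\times\BR$ is diffeomorphic
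to $\BR^4$ \cite[Proposition 2.1]{cn}.

\begin{lemma}\label{lem:proper}
Let $M$ be closed, let $Q\subset M$ be finite and nonempty, and let
$X$ be a smoothing of $M\setminus Q$. If a Lie group of positive
dimension acts smoothly, effectively and properly on $X$, then $X$
admits a circle action.
\end{lemma}

\begin{proof}
The closure of a nontrivial one--parameter subgroup is a torus or a
closed copy of $\BR$. In the first case we are done. In the second,
$\BR$ acts properly, and hence freely, on $X$. The quotient map is
a principal $\BR$--bundle, which is trivial, so $X\cong W\times\BR$
for a connected smooth 3--manifold $W$.

Let $K$ be the complement in $M$ of small open balls about the
points of $Q$, with disjoint closures. It is a compact, connected
deformation retract of $X$. By properness, some element of $\BR$
moves $K$ off itself, and hence into one of the punctured balls.
The homotopy equivalence $K\ra X$ therefore factors, up to
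homotopy, through $S^3$. So $\pi_1(W)$ and $H_2(W;\BZ)$ are
trivial. If $W$ is closed, then $W\cong S^3$ by the Poincar\'e
conjecture and $X\cong S^3\times\BR$. If not, then $W$ is
contractible and $X\cong\BR^4$. Both manifolds admit circle
actions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isom} and Theorem
\ref{thm:list}]
The isometry group of a connected Riemannian manifold, complete or
not, is a Lie group which acts smoothly and properly, and a Killing
field of a complete metric generates a one--parameter group of
isometries \cite[Sections I.4 and VI.3]{kn}. Corollary
\ref{cor:isom} thus follows from Lemma \ref{lem:proper} and Theorem
\ref{thm:R4}.

In Theorem \ref{thm:list}, (1) implies (2) by Lemma
\ref{lem:proper}, and (2) implies (1) by averaging a metric.
Theorems \ref{thm:fill} and \ref{thm:FP} show that (2) implies (3).
For the converse, each of $S^4$, $\CP^2$, $\overline{\CP}^2$ and
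$S^2\times S^2$ has a circle action with a fixed 2--sphere. The
local model $\BC\times\BR^2$ has an equivariant reflection, so any
connected sum of these manifolds can be formed equivariantly at
points of the fixed spheres. The resulting action still has a fixed
surface. Any finite set can be moved into that surface by a
diffeomorphism, so its complement admits a circle action.
\end{proof}

\end{document}
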